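\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Bs}{\mathbf{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\title{Boundedness of Stable Pairs in Large Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in all sufficiently large characteristics, the stable pairs with given dimension, volume and rational coefficients form a bounded family and lift to characteristic zero.
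\end{abstract}

\maketitle

\section{Introduction}

The construction of moduli spaces of varieties of general type rests on the following question, which goes back to Koll\'ar \cite{Ko94} and Alexeev \cite{Al}.

\begin{question}\label{q}
Fix positive integers $n,N$ and a number $v>0$. Do the stable pairs $(X,B)$ of dimension $n$, with $NB$ integral and $(K_X+B)^n=v$, form a bounded family?
\end{question}

In characteristic zero it was settled by Hacon, McKernan and Xu.

\begin{theorem}[\cite{HMX18}]
Over an algebraically closed field of characteristic zero, the answer to Question \ref{q} is yes.
\end{theorem}

In positive characteristic the answer is known for surfaces, by Alexeev \cite{Al} and, uniformly over $\Z$, by Hacon and Kov\'acs \cite{HK}. Closely related is the conjecture that a bounded multiple of $K_X+B$ defines a birational map. Das \cite{Das} proved it for log surfaces, and Zhang \cite{Zh} obtained results for threefolds without boundary. To our knowledge, Question \ref{q} has remained open in positive characteristic for every $n\ge3$.

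We answer it in every dimension, outside finitely many characteristics.

\begin{theorem}\label{main}
Given $n,N,v$, there are integers $p_0,r_0$, a smooth $\Z$-scheme $S$ of finite type, and a flat projective family $(\mathcal X,\mathcal B)\to S$ of stable pairs, with $r_0(K_{\mathcal X/S}+\mathcal B)$ relatively very ample, such that the following holds. Every stable pair $(X,B)$ as in Question \ref{q}, over an algebraically closed field $k$ of characteristic $p\ge p_0$, is the fibre over a $k$-point of $S$.

In particular $r_0(K_X+B)$ is a very ample Cartier divisor, and $(X,B)$ lifts to $W(k)$.
\end{theorem}

Most of the work goes into the next statement, in which the volume is arbitrary.

\begin{theorem}\label{bir}
Given $n,N$, there are integers $p_1,r_1$ with the following property. Let $(X,B)$ be a projective log canonical pair of dimension $n$ over an algebraically closed field of characteristic $p\ge p_1$, with $NB$ integral and $K_X+B$ big. Then $|\lfloor m(K_X+B)\rfloor|$ defines a birational map for every $m\ge r_1$.
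\end{theorem}

Neither resolution of singularities nor the minimal model program is assumed in characteristic $p$. We do use the existence of good minimal models in characteristic zero (Theorem \ref{gmm}). This is classical for $n\le3$, and is proved in general in the recent preprints \cite{OA1,OA2,HJL}.

Here is a sketch of the argument. Let $\eps$ be the Seshadri constant of $K_X+B$ at the generic point. The Cartier operator gives a birational system in degree $O(1/\eps)$, so we have to bound $\eps$ from below. In a sequence of pairs with $p\to\infty$, the sections of high multiplicity at the generic point cut out the fibres of a separable fibration. The fibres have volume $O(\eps^j)$, where $j$ is their dimension, and the base is very positive at the same scale. A residue computation shows that the fibres are log birationally bounded. They can therefore be compared with one fixed klt pair of general type in characteristic zero. By semipositivity, the sections coming from this pair extend from the fibres to $X$ at a small cost, and this bounds $\eps$. When the volume is fixed, the same comparison identifies $X$ with the reduction of a stable pair of characteristic zero.

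Combining Theorem \ref{main} with the moduli theory in characteristic zero gives the following.

\begin{corollary}\label{moduli}
Given $n,v$, there is an integer $M$ such that:
\begin{enumerate}
\item The moduli space of stable varieties of dimension $n$ and volume $v$ over $\Q$ extends to a projective $\Z[1/M]$-scheme. Its points over any algebraically closed field $k$ in which $M\neq0$ are the isomorphism classes of all such varieties over $k$.
\item Let $\cO$ be a discrete valuation ring over $\Z[1/M]$, of equal or mixed characteristic. Every such variety over the fraction field of $\cO$ has stable reduction after a finite field extension.
\end{enumerate}
\end{corollary}

Several steps adapt known ideas. Lemma \ref{jets} is the method of Musta\c t\u a and Schwede \cite{MS}. Differentiating with respect to a general point, and finding fibrations from small Seshadri constants, go back in characteristic zero to \cite{EKL,Na,HwK}, and the base loci that we use are those of Ambro and Ito \cite{AI}. Lemma \ref{semipos} is a form of the semipositivity argument of Patakfalvi \cite{Pa} and Ejiri \cite{Ej}. Taking a limit of the boundaries and comparing volumes is the strategy of \cite{HMX13,HMX18}, used for surfaces over $\Z$ in \cite{HK}.

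\section{Preliminaries}

The integers $n$ and $N$ are fixed throughout. The field $k$ is algebraically closed of characteristic $p>2$, and $q$ always denotes a power of $p$.

\begin{definition}
Log canonical pairs are defined using all divisorial valuations. A \emph{stable pair} is a projective semi-log canonical pair $(X,B)$ of pure dimension $n$ with $K_X+B$ ample; see \cite[Chapter 5]{Ko13}. A \emph{stable variety} is a stable pair with $B=0$. It has \emph{stable reduction} if it extends to a flat projective family with stable fibres and $\Q$-Cartier relative canonical class.
\end{definition}

\begin{definition}\label{forms}
Let $(X,B)$ be a projective log canonical pair of dimension $n$ over $k$, with $NB$ integral and $K_X+B$ big. Put $F=k(X)$ and $\omega=\bigwedge^n\Omega^1_{F/k}$. For a divisorial valuation $D$ of $F$ and $s\in\omega^{m}$, put
\[
w_D(s)=\ord_D(s)+m .
\]
Let $a_D=1-\operatorname{coeff}_DB$ if $D$ is a divisor on $X$, and let $a_D=0$ otherwise. Then
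\[
R_m:=H^0(X,\lfloor m(K_X+B)\rfloor)=\{s\in\omega^m : w_D(s)\ge ma_D\text{ for all }D\subset X\}.
\]
Since the pair is log canonical, the elements of $R_m$ satisfy $w_D(s)\ge ma_D$ for \emph{all} $D$. We call $m$ \emph{admissible} if $m\equiv0$ or $1$ modulo $N$.
\end{definition}

The iterated Cartier operator $\Tr=\Tr_q:\omega\to\omega$ extends to a map $\omega^{1+q(m-1)}\to\omega^m$ by the rule $\Tr(\theta s^q)=\Tr(\theta)s$. At a smooth point outside $B$ we regard pluricanonical forms as functions, by choosing a local generator.

\begin{lemma}\label{trace}
We have $w_D(\Tr s)\ge w_D(s)/q$, and $\Tr(R_{1+q(m-1)})\subset R_m$ for admissible $m$. In the local ring $(\cO,\fm)$ of a smooth closed point:
\begin{enumerate}
\item $\Tr$ induces a surjection $\cO/J^{[q]}\to\cO/J$ for every ideal $J$;
\item $\mult\Tr(s)\ge\mult(s)/q-n$;
\item if $s\notin\fm^{[q]}$, then $\Tr(gs)$ is a unit for all $g$ in some class modulo $\fm^{[q]}$.
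\end{enumerate}
Moreover $\fm^{(n+b)q}\subset(\fm^b)^{[q]}$ for all $b$.
\end{lemma}

\begin{proof}
In local coordinates, $\Tr$ sends $\xi^\alpha\,d\xi/\xi$ to $\xi^{\alpha/q}d\xi/\xi$ if $q\mid\alpha$, and to $0$ otherwise. This gives the inequality and (1)--(3). The last inclusion is checked on monomials.

Let $s\in R_{1+q(m-1)}$. If $a_D=0$, then $w_D(\Tr s)\ge0$. If $a_D>0$, then the integer $w_D(\Tr s)$ exceeds $(m-1)a_D$. Since $a_D\le1$, and $(m-1)a_D$ or $ma_D$ is an integer, it is at least $ma_D$.
\end{proof}

\begin{definition}\label{seq}
We will work with sequences of pairs $(X_i,B_i)$ over fields $k_i$ of characteristic $p_i\to\infty$. We fix a non-principal ultrafilter and drop the index $i$. Every assertion is then understood for almost all $i$. The words \emph{fixed} and \emph{bounded}, the symbol $O(\cdot)$ and the constants $C$ refer to independence of $i$. So a bounded integer is fixed, and it is smaller than $p$.

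Let $u_i$ be points of a $\Z$-scheme of finite type, with values in separably closed fields of characteristic $p_i$. Let $U$ be a minimal closed subset containing almost all $u_i$, with its reduced structure. Then $U$ is integral and dominates $\Spec\Z$, and every nonempty open subset of $U$ contains almost all $u_i$. We say that $u=(u_i)$ is \emph{dense} in $U$.

To \emph{shrink} $U$ is to replace it by an integral \'etale $U$-scheme of finite type. The sequence lifts and stays dense. After shrinking, $U$ is smooth over $\Z$, and any given construction over its geometric generic point spreads out over $U$.
\end{definition}

We need three results from characteristic zero.

\begin{theorem}[\cite{OA1,OA2,HJL}; \cite{KMM} in dimension $3$]\label{gmm}
A projective log canonical pair $(Z,\Phi)$ over $\mathbb C$, with $\Phi$ rational and $K_Z+\Phi$ pseudo-effective, has a log minimal model whose log canonical divisor is semiample.
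\end{theorem}

\begin{theorem}[{\cite[5.3, 5.12, 5.13]{Ko13}}]\label{glue}
In characteristic $\ne2$, a stable pair is determined by its normalization $(\bar X,\bar D+\bar B)$, the conductor $\bar D$, and the induced involution of the normalization of $\bar D$. This involution is generically fixed point free and preserves the different. In characteristic zero, all such data with $(\bar X,\bar D+\bar B)$ log canonical and $K_{\bar X}+\bar D+\bar B$ ample come from a stable pair.
\end{theorem}

\begin{theorem}[\cite{HMX18,Fu,Ko23}]\label{ksb}
Stable varieties of dimension $n$ and volume $v$ are parametrized by a proper Deligne--Mumford stack over $\Q$ with projective coarse moduli space.
\end{theorem}

Theorem \ref{gmm} enters only through the following lemma. A \emph{log smooth family} is a smooth projective morphism $\mathcal Z\to U$ with connected geometric fibres, where $U$ is integral, flat and of finite type over $\Z$, together with a $\Q$-divisor $\Phi$ with coefficients in $[0,1]$ and relative simple normal crossing support.

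\begin{lemma}\label{spread}
Let $(\mathcal Z,\Phi)\to U$ be a log smooth family. After shrinking $U$, the following hold for all geometric points $u$.
\begin{enumerate}
\item The volume of $K_{Z_u}+\Phi_u$ is independent of $u$. We denote it by $\vol(\Phi)$.
\item If $\vol(\Phi)>0$, there are an integer $r_0$ and a flat projective family $(\mathcal Y,\Phi_{\mathcal Y})\to U$ of normal pairs, with $Y_u$ birational to $Z_u$. The divisor $r_0(K_{Y_u}+\Phi_{Y_u})$ is very ample, and the two pairs have the same pluricanonical forms in all degrees divisible by $r_0$.
\item If moreover $\lfloor\Phi\rfloor=0$ and $u$ has positive characteristic, then $(Y_u,\Phi_{Y_u})$ is sharply $F$-pure.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the geometric generic fibre. If $K+\Phi$ is not pseudo-effective, then by \cite[Theorem 2.2]{BDPP} it has negative degree on a complete intersection of very ample divisors on some birational model. This spreads out, so all the volumes vanish.

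Otherwise take a good minimal model and a common resolution. The pullback of $K+\Phi$ is the pullback of a semiample divisor on the minimal model, plus an effective divisor which is exceptional over that model. This decomposition spreads out, and so does the log canonical model. We get (1) and (2).

In (3) the generic fibre of $\mathcal Y$ is klt. After shrinking, the closed fibres are strongly $F$-regular by \cite{Ta}, and $r_0$ is invertible on $U$. Every point of positive characteristic specializes to a closed point. Sharp $F$-purity of geometric fibres is open in flat proper families of index prime to $p$ \cite{PSZ}, so (3) follows.
\end{proof}

\section{Proof of the Main Theorem}

Until the proof of Theorem \ref{bir} is complete, $(X,B)$ is a sequence of pairs as in Definitions \ref{forms} and \ref{seq}.

Let $\Omega$ be an algebraically closed extension of $k$ of infinite transcendence degree. A \emph{section of degree $m$} is an element of $R_m\otimes_k\Omega$. A \emph{generic point} is a point $x\in X(\Omega)$ lying over the generic point of $X$, so that $k(x)\cong F$. Any two generic points are conjugate under $\operatorname{Aut}(\Omega/k)$. We have $R_m\ne0$ for all large $m$, and a nonzero element of $R_m$ is a unit at every generic point. So we can raise the degree of a section by any large amount without changing its behaviour at generic points.

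For those $m$ for which $R_m$ maps $X$ birationally onto its image $X_m\subset\mathbb P(R_m)$, let $\eps_m$ be the Seshadri constant of $\cO_{X_m}(1)$ at a generic point. Put
\[
\eps=\min\{1,\ \sup_m\eps_m/m\}>0 .
\]

\begin{lemma}\label{jets}
Let $x\ne y$ be generic points.
\begin{enumerate}
\item If $q$ is large and $m\ge3(n+2)q/\eps$, the sections of degree $m$ surject onto $\cO_x/\fm_x^{(n+2)q}\oplus\cO_y/\fm_y^{(n+2)q}$.
\item If $m$ is admissible and $m-1\ge3(n+2)/\eps$, they surject onto $\cO_x/\fm_x^2\oplus\cO_y/\fm_y^2$. Hence $R_m$ defines a birational map.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $m'$ with $\eps_{m'}>\frac56\eps m'$. Averaging two nef classes shows that the Seshadri constant of $\cO_{X_{m'}}(1)$ at $\{x,y\}$ exceeds $\frac5{12}\eps m'$. By Serre vanishing on the blow-up, for large $l$ the sections of degree $lm'$ separate jets of order $\lfloor\frac25\eps lm'\rfloor$ at both points together. This gives (1). Part (2) follows from (1) in degree $1+q(m-1)$ and Lemma \ref{trace}.
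\end{proof}

Let $m_0$ be the least multiple of $N$ with $m_0-1\ge(3n+7)/\eps$. Let $m_1$ be the least multiple of $N$ with $m_1-1>2/\eps+nm_0$. Both are $O(1/\eps)$.

For a section $s$ of degree $m\geq 1$, put $\mu_x(s)=\mult_x(s)/(\eps m)$. Let $\Bs_a(x)$ be the common zero set, in the smooth locus of $X_\Omega\setminus B$, of all sections with $\mu_x(s)\ge a$. It increases with $a$ and is invariant under $\operatorname{Aut}(\Omega/k(x))$. After taking powers, it is cut out by finitely many such sections of one degree.

If $\eps<1$, then $\Bs_2(x)$ has positive dimension at $x$. Otherwise B\'ezout's theorem would give $\eps_m\ge2\eps m$ for some $m$.

\begin{lemma}\label{transitive}
For fixed $a$ there is a constant $C_a$ such that, for every generic point $y\in\Bs_a(x)$ and every $b$,
\[
\Bs_b(y)\subset\Bs_{C_a(b+1)}(x).
\]
\end{lemma}

\begin{proof}
Let $s\neq 0$ be a section of degree $m$. For large $q$ put
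\[
l=\Bigl\lfloor\frac{q}{(\mu_y(s)+1)\eps m}\Bigr\rfloor .
\]
Then $\mult_ys^l<q$ and $lm\le q/\eps$. By Lemmas \ref{jets}(1) and \ref{trace}(3), there is a section $g$ of degree $1+q(m_0-1)-lm$ such that $s'=\Tr(gs^l)$ does not vanish at $y$. The section $s'$ has degree $m_0$, and $y\in\Bs_a(x)$. With Lemma \ref{trace}(2) we get
\[
\frac{\mu_x(s)}{\mu_y(s)+1}-n-1\le\mult_xs'<a\eps m_0 .
\]
Take $C_a\ge a\eps m_0+n+1$. Then $\mu_x(s)\ge C_a(b+1)$ implies $\mu_y(s)\ge b$.
\end{proof}

\begin{definition}
A $k$-subspace $A\subset F$ is \emph{bounded} if $\tau\cdot(k+A)\subset R_m$ for some $m=O(1/\eps)$ and some nonzero $\tau\in R_m$. An element of $F$ is bounded if its span is.
\end{definition}

Sums and products of bounded subspaces are bounded, and so are inverses of nonzero bounded elements. Thus the bounded elements form a subfield $\mathbb F$ of the ultraproduct of the fields $F$. It has characteristic zero.

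Choose $0\ne s_0\in R_{m_1}$, and let $W=R_{m_1}/s_0\subset F$. This subspace is bounded. It generates $F$, so it contains a separating transcendence basis $z_1,\dots,z_n$. Put $\partial_l=\partial/\partial z_l$.

\begin{lemma}\label{derivative}
If $A$ is bounded, so is $\partial_lA$.
\end{lemma}

\begin{proof}
We may assume $W\subset A$. Let $\tau A\subset R_m$, and let $g_1,\dots,g_n\in A$. For a prime divisor $D\subset X$, let $\gamma\ge0$ be the largest order of a pole of an element of $A$ along $D$. Then $w_D(\tau)\ge ma_D+\gamma$.

The number $w_D(dg_1\wedge\dots\wedge dg_n)$ is at least $-n\gamma$, and it is at least $1$ if $\gamma=0$. So it is at least $1-(n+1)\gamma$. Therefore
\[
\tau^{n+1}dg_1\wedge\dots\wedge dg_n\in R_{(n+1)m+1}.
\]
The form $\tau^{n+1}dz_1\wedge\dots\wedge dz_n$ now shows that $\partial_lA$ is bounded.
\end{proof}

We can now construct the fibration. For a subfield $E\subset F$, we write $ER_m$ for the $E$-span of $R_m$ in $\omega^m$.

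\begin{proposition}\label{fibration}
Suppose $\eps<1$. There are a field $k\subset E\subset F$, with $F/E$ regular of transcendence degree $j\ge1$, and a bounded subspace $1\in A\subset E$, such that:
\begin{enumerate}
\item $\dim_EER_m\le(C\eps m+1)^j$ for all $m$;
\item for every fixed $b$, the space $A$ separates $b$-jets at a generic point of a model of $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the fibres.}
For each fixed integer $a\ge2$, the dimension of $\Bs_a(x)$ at $x$ is a fixed number between $1$ and $n$. It is non-decreasing in $a$, so it takes one value $j$ for all fixed $a\ge a_0$. Put $d=n-j$.

Let $V\subset X_\Omega$ be the closure of a $j$-dimensional component of $\Bs_{a_0}(x)$ through $x$. Let $y\in V$ be generic over $\overline{k(x)}$. Since $y$ specializes to $x$, it is a generic point of $X$.

For fixed $a\ge a_0$, the variety $V$ is also a component of $\Bs_a(x)$. So $\Bs_a(x)=V$ near $y$. By Lemma \ref{transitive}, $\Bs_a(y)\subset V$ near $y$ for every fixed $a\ge a_0$. Both sides have dimension $j$ at $y$, so they agree near $y$.

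Now conjugate $y$ to $x$. We find that $V$ is smooth at $x$, and that
\begin{equation}\label{germ}
\Bs_a(x)=V\text{ near }x\qquad\text{for every fixed }a\ge a_0.
\end{equation}
Thus $V=V_x$ is canonically attached to $x$, and we have shown that $V_y=V_x$.

\smallskip
\emph{Step 2: a lower bound for jets.}
Write $(\cO,\fm)$ for the local ring of $X_\Omega$ at $x$. Let $\rho(b)$ be the rank of $W\otimes\Omega\to\cO/\fm^{b+1}$.

\smallskip
\emph{Claim. Let $c\ge n+b+1$ be an integer. Let $\fb\subset\cO$ be generated by sections $\sigma_\nu$ of one degree $m$ with $\mu_x(\sigma_\nu)\ge c$. Let $t$ be a section of degree $m'$ lying in $\fb+\fm^{\lceil c\eps m'\rceil}$. If $\fb+(t)$ has height $e$, then $\rho(b)\ge\binom{b+e}{e}$.}
\smallskip

By Lemma \ref{jets}(2) there are sections $\zeta_1,\dots,\zeta_{n-e}$ of degree $m_0$ which are part of a regular system of parameters, and for which $I=(\fb,t,\zeta)$ is $\fm$-primary. Choose sections $\phi_\alpha$ of one degree which span $\cO/I$. For large $q$, put $l=\lceil q/(\eps m)\rceil$ and $l'=\lceil q/(\eps m')\rceil$. Then
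\[
\fb^l\subset\fm^{cq},\qquad t^{l'}\in\fb+\fm^{cq}.
\]
Filter $\cO'=\cO/(\fm^{cq}+(\zeta)^{[q]})$ first by monomials in $\sigma$, and then by monomials in $t$ and $\zeta$. Each graded piece is killed by $I$, and is generated by one monomial
\[
\sigma^\beta t^{l''}\zeta^\gamma,\qquad |\beta|<l,\quad l''<l',\quad \gamma_1,\dots,\gamma_{n-e}<q .
\]
So the products of these monomials with the $\phi_\alpha$ span $\cO'$. This remains true if each monomial is multiplied by a unit.

The products have degree at most $q(2/\eps+nm_0)$ plus a number independent of $q$. Hence the sections of degree $1+q(m_1-1)$ surject onto $\cO'$. In turn $\cO'$ surjects onto $\cO/J^{[q]}$, where $J=(\zeta)+\fm^{b+1}$. By Lemma \ref{trace}, the sections of degree $m_1$ surject onto $\cO/J$. This proves the claim.

Taking $t=0$ and using \eqref{germ}, we get
\begin{equation}\label{lower}
\rho(b)\ge\binom{b+d}{d}\qquad\text{for every fixed }b.
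\end{equation}

\smallskip
\emph{Step 3: an upper bound for jets, and the proof of (1).}
Use the coordinates $\xi_l=z_l-z_l(x)$. Let $G_b\subset\Omega[\xi]$ be the space of degree $b$ parts of the elements of $W\otimes\Omega$ lying in $\fm^b$. It is defined over $k(x)=F$, and $\rho(b)=\sum_{b'\le b}\dim G_{b'}$.

The operator $\partial/\partial\xi_l$ maps $G_b$ into $G_{b-1}$. To see this, let $\hat g\in F[[\xi]]$ be the Taylor series of $g\in W$. Applying $\partial_l$ to its coefficients gives $\partial\hat g/\partial\xi_l$. So if $P=\sum c_\nu\hat g_\nu$ has order $b$, with $c_\nu\in F$ and $g_\nu\in W$, then
\[
\sum(\partial_lc_\nu)\hat g_\nu=\partial_lP-\partial P/\partial\xi_l .
\]
Here $\partial_lP$ has order at least $b$, which proves the assertion.

Let $h=\lceil a_0\eps m_1\rceil$, a fixed integer. Suppose that $G_h$ vanishes at $e$ linearly independent vectors. Take them as the first $e$ coordinate axes. For $b<p$, no monomial of an element of $G_b$ has exponent $\ge h$ in one of these $e$ variables. Otherwise a suitable derivative would be an element of $G_h$ containing the $h$-th power of that variable. Hence
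\begin{equation}\label{upper}
\rho(b)\le h^e(b+1)^{n-e}\qquad\text{for every fixed }b.
\end{equation}

The elements of $W\otimes\Omega$ lying in $\fm^h$ vanish on $V$. So $G_h$ vanishes on $T_xV$, and \eqref{upper} holds with $e=j$. By \eqref{lower} it cannot hold with $e=j+1$. Therefore
\begin{equation}\label{tangent}
\text{the zero set of $G_h$ is exactly $T_xV$.}
\end{equation}

Fix $b$ with $\binom{b+d+1}{d+1}>h^j(b+1)^d$, and put $c=\max\{a_0,n+b+1\}$. We claim that for every section $s$ of degree $m\ge1$,
\begin{equation}\label{order}
s|_V\ne0\quad\Longrightarrow\quad\mult_x(s|_V)<c\eps m .
\end{equation}
Suppose not. Take $\fb$ as in Step 2, cutting out $\Bs_c(x)$. Its radical is the ideal of $V$. So for a large power $q'$ of $p$, the section $t=s^{q'}$ lies in $\fb+\fm^{\lceil c\eps mq'\rceil}$. The ideal $\fb+(t)$ has height $d+1$. The Claim now contradicts \eqref{upper} with $e=j$.

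By \eqref{order}, the sections of degree $m$ restrict on $V$ to a space of dimension at most $(c\eps m+1)^j$. This gives (1), once $V$ is identified with a generic fibre.

\smallskip
\emph{Step 4: separability.}
By \eqref{tangent}, there are $d$ elements of $W\otimes k(x)$ of multiplicity $h$ at $x$ whose initial forms are a regular sequence. Near $x$ they define a $k(x)$-scheme of dimension $j$ and multiplicity $h^d$, which contains $V$.

Let $V_0\subset X_{k(x)}$ be the image of $V$, with its reduced structure. Since $V$ is invariant under $\operatorname{Aut}(\Omega/k(x))$, it is the support of $(V_0)_\Omega$. The length of $(V_0)_\Omega$ along $V$ is a power of $p$, and it is at most $h^d<p$. So $V_0$ is geometrically integral. Thus the Hilbert point $[V]$ is defined over $k(x)$.

Put $E=k([V])\subset k(x)=F$. The isomorphism $k(x)\cong k(y)$ sends $[V_x]$ to $[V_y]=[V_x]$. So it is an isomorphism over $E$, and it identifies $F$ with the function field of $V$ over $E$. Hence $F/E$ is regular, with geometric generic fibre $V$. This proves (1).

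\smallskip
\emph{Step 5: functions on the base.}
Renumber so that $z_1,\dots,z_j$ give coordinates on $V$ at $x$. Let $\vartheta_1,\dots,\vartheta_j$ be the dual derivations of $F/E$. By Lemma \ref{derivative}, the Taylor coefficients of order $\le h$ of the elements of $W$ are bounded. So $G_h$ is defined over $\mathbb F$.

By \eqref{tangent}, the coefficient vector of $\vartheta_l$ in the basis $\partial_1,\dots,\partial_n$ is the unique zero of $G_h$ whose first $j$ coordinates are those of the $l$-th unit vector. The uniqueness holds over the ultraproduct of the fields $\Omega$, which is algebraically closed. Since $\mathbb F$ is perfect, the vector has coordinates in $\mathbb F$. So $\vartheta_l$ takes bounded subspaces to bounded subspaces.

Let $g_1,\dots,g_r\in W$ be an $E$-basis of $EW$. By (1), $r$ is bounded. By \eqref{order}, the matrix $(\vartheta^\gamma g_\nu)$ with $|\gamma|\le c\eps m_1$ has rank $r$. For $g\in W$, write $g=\sum c_\nu(g)g_\nu$ with $c_\nu(g)\in E$. Then $\vartheta^\gamma g=\sum c_\nu(g)\vartheta^\gamma g_\nu$. By Cramer's rule,
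\[
A=k+\sum_\nu c_\nu(W)\subset E
\]
is bounded.

If $d=0$, then (2) is trivial. Otherwise define $\rho^A$ and $G^A_b$ for $A$, on a model of $E$, as we did for $W$. Since $W\subset\sum Ag_\nu$, inequality \eqref{lower} gives $\rho^A(b)\ge\frac1r\binom{b+d}{d}$ for every fixed $b$.

Suppose that for some fixed $b_0$, the space $G^A_{b_0}$ does not contain all forms of degree $b_0$. Then it is killed by a nonzero homogeneous differential operator $\Lambda$ of order $b_0$ with constant coefficients. The spaces $G^A_b$ are stable under differentiation, so $\Lambda$ kills $G^A_b$ for all $b<p$. For such $b$, it maps the polynomials of degree $\le b$ onto those of degree $\le b-b_0$. Hence
\[
\rho^A(b)\le\binom{b+d}{d}-\binom{b-b_0+d}{d}.
\]
For large fixed $b$ this is a contradiction, which proves (2).
\end{proof}

Next we compare the generic fibre with a family over $\Z$. Let $E^s\subset\overline E$ be the separable and algebraic closures of $E$. Choosing a top form on $E$, we identify $\omega$ with the top forms of $F/E$. A divisorial valuation of $FE^s/E^s$ is unramified over $F$. So $a_D$ and $w_D$ make sense for it.

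\begin{proposition}\label{sandwich}
Let $F/E$ be regular of transcendence degree $j\ge1$. Assume that Proposition \ref{fibration}(1) holds, and that $E/k$ has a transcendence basis of bounded elements. Then there are a log smooth family $(\mathcal Z,\Phi)\to U$ and a dense sequence $u\in U(E^s)$ such that $Z_u$ has function field $FE^s$, and:
\begin{enumerate}
\item $R_m\subset H^0(Z_u,\lfloor m(K_{Z_u}+\Phi_u)\rfloor)$ for all $m$;
\item for fixed rational $\delta\in(0,1)$ and all $m$, every section $s$ of $\lfloor m(K_{Z_u}+(1-\delta)\Phi_u)\rfloor$ satisfies $w_D(s)\ge ma_D$ for all divisorial valuations $D$ of $FE^s/E^s$.
\end{enumerate}
\end{proposition}

\begin{proof}
An $E$-basis of $EW$ contained in $W$ defines a geometrically integral model $Y\subset\mathbb P^{r-1}_E$ of $F/E$. By the assumed bound on $\dim_EER_m$, both $r$ and $\deg Y$ are bounded. Let $\Sigma$ be the union of the prime divisors $D$ of $Y$ which meet the smooth locus and have $a_D<1$. There are finitely many of them.

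\smallskip
\emph{Step 1: $\deg\Sigma$ is bounded.}
Let $d=n-j$, and let $y_1,\dots,y_d$ be a bounded transcendence basis of $E$. Let $y_{d+1},\dots,y_n$ be the affine coordinates of a general linear projection $Y\to\mathbb P^j_E$ with coefficients in $k$. They are bounded too. Put $E_0=k(y_1,\dots,y_{n-1})$ and $e=[E:k(y_1,\dots,y_d)]$.

Let $\Gamma$ be the regular projective curve over $E_0$ with function field $F$. The components of $\Sigma$ define closed points of $\Gamma$, of total degree $e\deg\Sigma$. They are disjoint from the polar divisor $P$ of $y_n$. Let $\omega_\Gamma$ be the invertible sheaf on $\Gamma$ of regular elements of $\omega$.

For large $q$, the residue map
\[
H^0(\Gamma,\omega_\Gamma(\Sigma+qP))\longrightarrow\bigoplus_{D\subset\Sigma}{\textstyle\bigwedge^{n-1}}\Omega^1_{k(D)/k}
\]
is onto. Residues commute with the Cartier operator, which is surjective on the right-hand side. Hence
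\begin{equation}\label{res}
\dim_{E_0}\Tr H^0(\Gamma,\omega_\Gamma(\Sigma+qP))\ge e\deg\Sigma .
\end{equation}

Since $y_n:\Gamma\to\mathbb P^1$ is finite, the module $\bigoplus_{l\ge0} H^0(\omega_\Gamma(\Sigma+lP))$ has finitely many generators $\theta_\alpha$ over the homogeneous coordinate ring of $\mathbb P^1$. So the space in \eqref{res} lies in the $E_0$-span of the forms $\Tr(\theta_\alpha y^\beta)$ with $0\le\beta_1,\dots,\beta_n\le q$.

For a prime divisor $D\subset X$, let $\gamma_D\ge0$ be the largest order of a pole of $y_1,\dots,y_n$ along $D$. We can arrange that, for some $c$ independent of $q$,
\[
w_D(\theta_\alpha)\ge\lfloor a_D\rfloor-c\gamma_D\qquad\text{for all }D\subset X .
\]
If $\gamma_D>0$, it suffices to take $c$ large. If $\gamma_D=0$ and $D$ is a point of $\Gamma$, the inequality holds by the choice of $\Sigma$. Among the remaining $D$ only finitely many fail, and on each of them some nonzero element of $k[y_1,\dots,y_{n-1}]$ vanishes. We multiply $\theta_\alpha$ by powers of these elements.

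For $q\ge c$, Lemma \ref{trace} and the integrality of $w_D$ now give
\[
w_D(\Tr(\theta_\alpha y^\beta))\ge\lfloor a_D\rfloor-(n+1)\gamma_D .
\]
As the $y_l$ are bounded, there is a nonzero $\tau\in R_{m'}$ with $m'=O(1/\eps)$ and $w_D(\tau)\ge m'a_D+\gamma_D$. Let $\tau'\in R_{m''}$ be the $(N-1)$-th power of a nonzero element of $R_{m_0+1}$. Then $N$ divides $m''+1$, so $w_D(\tau')\ge(m''+1)a_D$ whenever $a_D<1$. It follows that
\[
\tau'\tau^{n+1}\Tr(\theta_\alpha y^\beta)\in R_m,\qquad m=m''+(n+1)m'+1=O(1/\eps).
\]
By \eqref{res}, $e\deg\Sigma\le\dim_{E_0}E_0R_m\le e\dim_EER_m$. So $\deg\Sigma$ is bounded.

\smallskip
\emph{Step 2: the family.}
Since $\deg\Sigma<p$, the scheme $\Sigma$ is geometrically reduced. Geometrically reduced equidimensional subschemes of $\mathbb P^{r-1}$ of bounded degree have finitely many Hilbert polynomials \cite[Corollary 6.11]{Kl}. So $(Y,\Sigma)$ defines a sequence $u$ of points of a $\Z$-scheme of finite type. It is dense in some $U$.

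Take a log resolution of the generic fibre and shrink $U$. We get a log smooth family $(\mathcal Z^0,\mathcal S)\to U$, with $\mathcal S$ reduced and with geometrically irreducible strata. We choose $\mathcal S$ to contain the exceptional divisors and the preimages of $\Sigma$ and of the non-smooth locus. Then every prime divisor of $Z^0_u$ outside $\mathcal S_u$ has $a_D=1$.

The log discrepancies of $(Z_u^0,\mathcal S_u)$ are non-negative integers. They vanish exactly at the toroidal valuations. These are given by primitive vectors $\eta\in\mathbb N^l$ in the cones attached to the strata, so they are indexed independently of $u$. For each fixed $\eta$, the number $a_\eta\in\frac1N\Z\cap[0,1]$ has a fixed value $a(\eta)$.

Apply Dickson's lemma to each cone and each possible value of $a$. We get a finite set $\mathcal T$ of toroidal valuations with the following property. For every $\eta$, some $\eta'\in\mathcal T$ in the same cone satisfies $\eta'\le\eta$ componentwise and $a(\eta')=a(\eta)$.

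Let $\mathcal Z\to\mathcal Z^0$ be a smooth projective toroidal modification on which all members of $\mathcal T$ are divisors. Put $\Phi=\sum(1-a(\eta))D_\eta$, summed over the toroidal divisors $D_\eta$ of $\mathcal Z$. The sum is finite, so $a_\eta=a(\eta)$ holds for all its terms simultaneously. Now (1) follows from Definition \ref{forms}.

Let $s$ be as in (2). It is a section of $m(K_{Z^0_u}+\mathcal S_u)$. Therefore $w_D(s)\ge m$ if $D$ is not toroidal, and $w_\eta(s)\ge w_{\eta'}(s)$ if $\eta\ge\eta'$. Taking $\eta'\in\mathcal T$ gives
\[
w_\eta(s)\ge ma(\eta)\qquad\text{for all }\eta .
\]
If $\eta$ has coordinates $(\eta_1,\dots,\eta_l)$ in a cone of $\mathcal Z$, we also have $w_\eta(s)\ge m\delta\sum\eta_\nu$. So $w_\eta(s)\ge m$ outside a finite set of $\eta$ which depends only on $\delta$. On this finite set $a_\eta=a(\eta)$. This proves (2).
\end{proof}

The next lemma extends sections from the generic fibre. It concerns a single pair. Let $F/E$ be regular. Let $T$ be a normal projective model of $E$, and $f:X\dashrightarrow T$ the induced map. Only finitely many prime divisors of $X$ have image of codimension $\ge2$, and they induce divisorial valuations on $E$. After blowing up $T$, we may therefore assume:
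\begin{equation}\label{flat}
\text{every prime divisor of $X$ dominates $T$ or a prime divisor of $T$.}
\end{equation}
Then Weil divisors on $T$ pull back to $X$. We put $K_{X/T}=K_X-f^*K_T$.

\begin{lemma}\label{semipos}
Let $H$ be a big effective Cartier divisor on $T$. Let $m$ be a multiple of $N$, let $q>1$ satisfy $q\equiv1\pmod m$, and put $t=(1+q(m-1))/m$. Let $Q\subset\omega^m\otimes_E\overline E$ be a finite-dimensional $\overline E$-subspace such that:
\begin{enumerate}
\item $Q$ lies in the $\overline E$-span of those $s\in\omega^m$ with $w_D(s)\ge ma_D$ for all $D\subset X$ dominating $T$;
\item the iterated Cartier operator $\Tr_q$ of $F\overline E/\overline E$ maps $Q^t$ onto $Q$.
\end{enumerate}
Then for every rational $\lambda_0>0$ and all sufficiently large and divisible $l$,
\[
\dim_{\overline E}Q^l\le\dim_EE\cdot H^0\bigl(X,\ lm(K_{X/T}+B)+l\lambda_0f^*H\bigr).
\]
\end{lemma}

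\begin{proof}
By \eqref{flat}, we may remove closed subsets of codimension $\ge2$ from $X$ and $T$, so that $f$ becomes a flat morphism of smooth varieties. Let $T^+$ be the normalization of $T$ in $\overline E$, and let $X^+=X\times_TT^+$. The scheme $X^+$ is integral and $T^+$ is perfect. Every rational multiple of $H$ is Cartier on $T^+$.

The relative dualizing sheaf of the flat Gorenstein morphism $f$ commutes with base change. So the trace of the relative Frobenius gives a $q^{-1}$-linear endomorphism of $\cO_{X^+}(K_{X/T})$. At the generic point it is the operator in (2). For any Cartier divisor $M$ on $X^+$, it maps $H^0(K_{X/T}+qM)$ into $H^0(K_{X/T}+M)$.

For rational $\lambda>0$, put
\[
Q(\lambda)=Q\cap H^0\bigl(X^+,\ m(K_{X/T}+B)+\lambda f^*H\bigr).
\]
By (1) and the bigness of $H$, the set $Q(\lambda)$ spans $Q$ for large $\lambda$. Take
\[
M=(m-1)K_{X/T}+mB+(t\lambda/q)f^*H .
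\]
Since $t<q$, we have $Q(\lambda)^t\subset H^0(K_{X/T}+qM)$. So by (2), if $Q(\lambda)$ spans $Q$, then so does $Q(t\lambda/q)$. Iterating, we find that $Q(\lambda_0/2)$ contains a basis of $Q$.

This basis is defined over a finite normal cover $\pi:T'\to T$. Its monomials of degree $l$ are sections of
\[
\cO_X\bigl(lm(K_{X/T}+B)+\tfrac12l\lambda_0f^*H\bigr)\otimes f^*\pi_*\cO_{T'} .
\]
For some $c$ there is a generically bijective map $\pi_*\cO_{T'}\to\cO_T(cH)^{\oplus\deg\pi}$. Composing with it proves the lemma once $l\lambda_0\ge2c$.
\end{proof}

\begin{proposition}\label{epsilon}
The number $\eps$ is bounded away from zero.
\end{proposition}

\begin{proof}
We may assume $\eps<1$. Take $E$ and $A$ from Proposition \ref{fibration}, and put $d=n-j$. Since $A$ separates $1$-jets, Proposition \ref{sandwich} applies and gives $(\mathcal Z,\Phi)\to U$.

The system $R_{m_0}$ is birational, so $K_{Z_u}+\Phi_u$ is big. By Lemma \ref{spread}(1), the same is true on the generic fibre. Fix a rational $\delta\in(0,1)$ such that $\Psi=(1-\delta)\Phi$ still has $\vol(\Psi)>0$. Lemma \ref{spread} gives a sharply $F$-pure pair $(Y,\Psi_Y)$ over $\overline E$. We take its index $r_0$ divisible by $N$. It is fixed, so it is prime to $p$. Put $Q_m=H^0(Y,m(K_Y+\Psi_Y))$.

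By sharp $F$-purity, there is a power $q_0\equiv1\pmod{r_0}$ of $p$ such that $\Tr_{q_0}$ maps the sheaf $\cO_Y((1-q_0)(K_Y+\Psi_Y))$ onto $\cO_Y$. By Serre vanishing, it maps $Q_{1+q_0(m-1)}$ onto $Q_m$ for all large multiples $m$ of $r_0$. By iteration the same holds for every power of $q_0$.

Choose such an $m$, prime to $p$, with $Q_m^l=Q_{lm}$ for all $l$. Choose a power $q>1$ of $q_0$ with $q\equiv1\pmod m$. Then $Q=Q_m$ satisfies Lemma \ref{semipos}(2). It satisfies Lemma \ref{semipos}(1) by Proposition \ref{sandwich}(2).

Let $T$ be a model satisfying \eqref{flat} on which $A$ defines a morphism. Let $H$ be the polar divisor of $A$ on $T$, which is big and Cartier. Fix $b\geq1$. On the smooth locus of $T$, the space $A$ generically generates the sheaf of principal parts of order $b$ of $\cO_T(H)$. The determinant of this sheaf is $\binom{b+d}{d}H+\binom{b+d}{d+1}K_T$. So a multiple of $K_T+\frac{d+1}{b}H$ has a nonzero section.

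Apply Lemma \ref{semipos} with $\lambda_0=m/b$, and multiply by a power of this section. For large and divisible $l$ we get
\[
\dim Q_{lm}\le\dim_EE\cdot H^0\bigl(X,\ lm(K_X+B+\tfrac{d+2}{b}f^*H)\bigr).
\]
Let $\tau A\subset R_{m_2}$, with $\tau\neq0$ and $m_2=O(1/\eps)$. As a section, $\tau$ vanishes along $f^*H$. So multiplication by a power of $\tau$ embeds the space on the right into $ER_{m'}$, where $m'=lm(1+(d+2)m_2/b)$. Letting $l\to\infty$ in Proposition \ref{fibration}(1), we obtain
\[
\vol(\Psi)\le j!\,C^j\Bigl(\eps+\frac{(d+2)\eps m_2}{b}\Bigr)^j .
\]
The left side is a fixed positive number. The constant $C$ and the bound on $\eps m_2$ do not depend on $b$. Taking $b$ large gives a fixed positive lower bound for $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bir}]
If the theorem fails, there are pairs $(X_i,B_i)$ with $p_i\ge i$ such that $R_m$ is not birational for some $m\ge i$. By Proposition \ref{epsilon} and Lemma \ref{jets}, $R_m$ is birational for all admissible $m$ above a fixed bound. Every integer above a larger fixed bound is a sum of such $m$. This is a contradiction.
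\end{proof}

We are ready to prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
There are only countably many families $(\mathcal X,\mathcal B)\to S$ of the kind in the statement, with $r_0$ arbitrary. Enumerate them. If the theorem fails, there are stable pairs $(X_i,B_i)$ of volume $v$, with $p_i\ge i$, which are not fibres of the first $i$ families. We will show that almost all of them are fibres of one family, which is a contradiction.

Let $(X_\nu,\Delta_\nu)$ be the components of the normalization, where $\Delta_\nu$ includes the conductor. By Theorem \ref{bir} each has volume at least $r_1^{-n}$, so their number is fixed.

For each component and each $m\ge r_1$, the image of the map defined by $R_m$ has degree at most $m^nv$. Hence $\dim R_m\le m^nv+n$. With Proposition \ref{epsilon}, this shows that Proposition \ref{sandwich} applies with $E=k$. We get log smooth families $(\mathcal Z_\nu,\Phi_\nu)$. Applying Definition \ref{seq} to the product of their bases, we may assume that they have a common base $U$.

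For every fixed rational $\delta\in(0,1)$, Proposition \ref{sandwich} and Lemma \ref{spread}(1) give
\[
\vol((1-\delta)\Phi_\nu)\le(K_{X_\nu}+\Delta_\nu)^n\le\vol(\Phi_\nu).
\]
The middle terms add up to the fixed number $v$. By continuity of the volume on the generic fibre, $v=\sum_\nu\vol(\Phi_\nu)$. So the second inequality is an equality for every $\nu$.

Let $(Y_\nu,\Phi_{Y_\nu})$ be the fibre at $u$ of the family in Lemma \ref{spread}(2). Compute all canonical divisors with one rational form. Let $P$ and $P'$ be the pullbacks of $K_{X_\nu}+\Delta_\nu$ and $K_{Y_\nu}+\Phi_{Y_\nu}$ to a common normal projective model. Both are semiample, and Proposition \ref{sandwich}(1) shows that $\Xi=P'-P$ is effective. From
\[
0=P'^n-P^n=\sum_{l=0}^{n-1}\Xi\cdot P^l\cdot P'^{\,n-1-l}
\]
we get $\Xi\cdot P^{n-1}=0$. So $\Xi$ is exceptional over $X_\nu$. Thus $P$ and $P'$ have the same sections in all sufficiently divisible degrees. It follows that $P=P'$ and $(X_\nu,\Delta_\nu)\cong(Y_\nu,\Phi_{Y_\nu})$.

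The normalization of $(X,B)$ is therefore the fibre at $u$ of a fixed family over $U$. Its generic fibre is log canonical, with ample log canonical divisor. Shrink $U$ so that the components of the boundary are geometrically irreducible. The conductor is then a fixed union $\mathcal D$ of these components. After shrinking again, the normalization of $\mathcal D$ and the different on it are compatible with passing to fibres.

By Theorem \ref{glue}, the gluing involution preserves the different. So it preserves the ample log canonical divisor on the normalization of $\mathcal D_u$. It is therefore a $k$-point of a $U$-scheme of finite type, the scheme of polarized automorphisms. By Definition \ref{seq} we may replace $U$ by a subscheme of this scheme in which these points are dense.

On the generic fibre we now have an involution which is generically fixed point free and preserves the different. By Theorem \ref{glue}, it defines a stable pair in characteristic zero. Spread this pair out, together with its normalization and a log resolution of the normalization. After shrinking $U$, we get a family of the required kind. Its fibre at $u$ has the same normalization, conductor and involution as $(X,B)$. By Theorem \ref{glue}, it is isomorphic to $(X,B)$.

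Finally, a $k$-point of the smooth $\Z$-scheme $S$ lifts to $W(k)$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{moduli}]
Spread out the stack of Theorem \ref{ksb}, with its universal family and its coarse moduli space. We get a proper Deligne--Mumford stack $\mathcal M$ over some $\Z[1/M]$. It has a projective coarse space and carries a family of stable varieties, polarized by a multiple of the relative canonical class.

Over $\mathcal M\times\mathcal M$, consider the natural map from the isomorphisms in $\mathcal M$ to the isomorphisms between the fibres of the family. Its source and target are of finite type, and it is an isomorphism over $\Q$. So it is an isomorphism after enlarging $M$.

Now take $S$ from Theorem \ref{main}, keeping the components on which $\mathcal B=0$ and the fibres have dimension $n$ and volume $v$. On any integral subscheme of $S$ which dominates $\Spec\Z$, the family is pulled back from $\mathcal M$ over a dense open subset. By Noetherian induction, after enlarging $M$, every geometric fibre over $S[1/M]$ occurs in $\mathcal M$. We also take $M$ divisible by all primes less than $p_0$. Then (1) follows from Theorem \ref{main}, and (2) from the valuative criterion of properness for $\mathcal M$.
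\end{proof}

\begin{remark}
The proof gives no explicit value for $p_0$ or $r_0$, and it leaves Question \ref{q} open for the finitely many primes $p<p_0$. In characteristic zero, \cite{HMX18} allows the coefficients to lie in any set satisfying the descending chain condition. Our argument uses a common denominator, already in Lemma \ref{trace}.
\end{remark}

\begin{remark}
Corollary \ref{moduli} describes the geometric points of the moduli space. We do not claim that $\mathcal M$ captures every infinitesimal deformation of a stable variety in characteristic $p$.
\end{remark}

\begin{thebibliography}{HMX18}

\bibitem[Al]{Al} V.~Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. 5 (1994).

\bibitem[AI]{AI} F.~Ambro and A.~Ito, \emph{Successive minima of line bundles}, arXiv:1901.09341.

\bibitem[BDPP]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

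\bibitem[Das]{Das} O.~Das, \emph{Boundedness of log-pluricanonical maps for surfaces of log-general type in positive characteristic}, arXiv:2003.13324.

\bibitem[EKL]{EKL} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[Ej]{Ej} S.~Ejiri, \emph{Weak positivity theorem and Frobenius stable canonical rings of geometric generic fibers}, J. Algebraic Geom. 26 (2017).

\bibitem[Fu]{Fu} O.~Fujino, \emph{Semipositivity theorems for moduli problems}, Ann. of Math. 187 (2018).

\bibitem[HK]{HK} C.~Hacon and S.~Kov\'acs, \emph{On the boundedness of slc surfaces of general type}, Ann. Sc. Norm. Super. Pisa 19 (2019).

\bibitem[HMX13]{HMX13} C.~Hacon, J.~McKernan and C.~Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. 177 (2013).

\bibitem[HMX18]{HMX18} C.~Hacon, J.~McKernan and C.~Xu, \emph{Boundedness of moduli of varieties of general type}, J. Eur. Math. Soc. 20 (2018).

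\bibitem[HJL]{HJL} Z.~Hu, Y.~Ji and K.~Liu, \emph{Log abundance via pluricanonical nonvanishing}, arXiv:2612.25116.

\bibitem[HwK]{HwK} J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. 325 (2003).

\bibitem[KMM]{KMM} S.~Keel, K.~Matsuki and J.~McKernan, \emph{Log abundance theorem for threefolds}, Duke Math. J. 75 (1994); corrections, ibid. 122 (2004).

\bibitem[Kl]{Kl} S.~Kleiman, \emph{Les th\'eor\`emes de finitude pour le foncteur de Picard}, SGA 6, Expos\'e XIII.

\bibitem[Ko94]{Ko94} J.~Koll\'ar, \emph{Log surfaces of general type; some conjectures}, Contemp. Math. 162 (1994).

\bibitem[Ko13]{Ko13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem[Ko23]{Ko23} J.~Koll\'ar, \emph{Families of varieties of general type}, Cambridge University Press, 2023.

\bibitem[MS]{MS} M.~Musta\c t\u a and K.~Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. 358 (2014).

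\bibitem[Na]{Na} M.~Nakamaye, \emph{Seshadri constants and the geometry of surfaces}, arXiv:math/0301251.

\bibitem[OA1]{OA1} OpenAI, \emph{Log abundance in characteristic zero}, preprint, 24 September 2026, github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, \emph{Minimal models and Mori fibre spaces for generalized log canonical $\Q$-pairs}, preprint, 24 September 2026, github.com/openai/math.

\bibitem[Pa]{Pa} Zs.~Patakfalvi, \emph{Semi-positivity in positive characteristics}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[PSZ]{PSZ} Zs.~Patakfalvi, K.~Schwede and W.~Zhang, \emph{$F$-singularities in families}, Algebr. Geom. 5 (2018).

\bibitem[Ta]{Ta} S.~Takagi, \emph{An interpretation of multiplier ideals via tight closure}, J. Algebraic Geom. 13 (2004).

\bibitem[Zh]{Zh} L.~Zhang, \emph{Frobenius stable pluricanonical systems on threefolds of general type in positive characteristic}, arXiv:2010.08897.

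\end{thebibliography}

\end{document}
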